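# Property (T) and torsion in sparse random simplicial complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the fundamental group and the integer homology of the Linial–Meshulam complex $Y_k(n,d/n)$ for all $d$ above a constant. For $k=2$, the fundamental group is with high probability the free product of a group with Kazhdan's property (T) and a free group as soon as $d\to\infty$. This was known for $d\ge(1+\varepsilon)\log n$, and it establishes the threshold predicted by Hoffman, Kahle and Paquette. For large fixed $d$, the probability of such a decomposition has an explicit limit strictly between $0$ and $1$. For every $k\ge2$, we show that $H_{k-1}$ is torsion-free with high probability if and only if $n^{k-2}(de^{-d})^5\to0$. This disproves a conjecture of Łuczak and Peled in every dimension.

Property (T) is obtained from a method that Alt, Ducatez and Knowles developed for critical Erdős–Rényi graphs: a degree-dependent matrix inequality, derived from an Ihara–Bass formula, is combined with a pruning that changes each surviving degree by a bounded amount.

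## 1. Introduction

The subject of this paper is the topology of sparse random simplicial complexes. The basic model is the Linial–Meshulam complex $Y=Y_k(n,d/n)$ [LM, MW]. It has $n$ vertices, contains every simplex of dimension less than $k$, and contains each $k$-simplex independently with probability $d/n$.

For $k=1$ this is the Erdős–Rényi graph. It becomes connected at $d=\log n$, but already for constant $d>1$ it consists of a giant component and small pieces that are completely understood. For $k\ge2$, two strong analogues of connectivity are property (T) for $\pi_1(Y)$, when $k=2$, and the vanishing of $H_{k-1}(Y;\mathbb Z)$. For both, the counterpart of the connectivity threshold is known. To our knowledge, the counterpart of the giant component has been missing.

Let first $k=2$. With high probability, $\pi_1(Y)$ is free for fixed $d<2.455\ldots$ [ALLM, New], and it is nontrivial for $d\le n^{1/2-\varepsilon}$ [BHK]. Hoffman, Kahle and Paquette [HKP1] proved that property (T) appears at $d=2\log n$. They also proved that for $d\ge(1+\varepsilon)\log n$ the group is the free product of a group with property (T) and a free group. They predicted that the true threshold for such a decomposition, with a nontrivial (T) factor, is at $d\asymp1$.

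For the integer homology, the vanishing threshold $d=k\log n$ was found by Łuczak and Peled [ŁP] for $k=2$ and by Newman and Paquette [NP] in general, after its order was determined in [HKP2]. These works exclude torsion only when $d$ is at least of order $\log n$. Experiments [KLNP] show a burst of torsion near the constant $c_k$ at which top homology emerges [LiP]. Łuczak and Peled conjectured that $H_{k-1}(Y;\mathbb Z)$ is torsion-free with high probability whenever $d$ stays away from $c_k$.

We answer both questions. Roughly, for $d$ above a constant, $Y$ consists of a rigid bulk and of small *defects*, and the following holds.

1. For $k=2$, the bulk has property (T). The defects contribute free generators and relations within the bulk, except for certain annuli and Möbius strips. These disappear exactly when $d\to\infty$.
2. For every $k$, the homology is a direct sum over the defects. For $k\ge3$, cones over the five-vertex Möbius strip produce torsion up to $d=\frac{k-2}{5}\log n+\log\log n+O(1)$, and beyond this point there is no torsion.

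Our approach to property (T) comes from the work of Alt, Ducatez and Knowles [ADK]. To handle graphs whose degrees do not concentrate, they bound the centred adjacency matrix by a diagonal matrix that depends on the degrees, using the nonbacktracking estimate of [BBK]. They then prune the graph so that the removed edges form a graph of small degree. We use the same two steps, in all $n$ vertex links at once and at constant degree. The diagonal bound shows that large degrees do no harm, so only small degrees need to be pruned.

Several other ideas have precedents. Iteratively pruned cores of sparse graphs appear in [AK, CO], and Żuk's criterion was applied to $Y$ in [HKP1]. Our homological argument combines the isoperimetric inequality of [MW], the exploration of connected supports of cocycles from [CDKS], and the use of spans and determinant bounds from [HKP2, ŁP, NP]. The relation between Möbius strips, total unimodularity and relative torsion is studied in [DHK]. Mészáros [Més] used cocycles supported on five-cycles to study the $2$-torsion of determinantal hypertrees.

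The paper is arranged as follows. Sections 2–4 contain the results, the notations and a sketch of the proof. Section 5 shows that the defects are small. Sections 6 and 7 prove property (T) for the bulk. Sections 8 and 9 compute the effect of the defects on the fundamental group and on the homology, and Section 10 concludes. The appendix counts triangulated bands.

*Convention.* The dimension $k\ge2$ is fixed and $n\to\infty$, while $d$ may depend on $n$. The constants $C$ and $d_0$ depend only on $k$, and $d_0$ is taken large enough. An event holds with high probability (w.h.p.) if its probability tends to $1$.

## 2. Results

Let $\theta$ be the smallest solution in $[0,1]$ of $\theta=e^{-d(1-\theta)^2}$. With $x=d\theta(1-\theta)$, define
$$
\mu(d)=\sum_{m\ge5}\frac{2^m-2m(m-2)}{4m}\,x^m,\qquad
\mu'(d)=\sum_{m\ge6}\frac{2^m-2(m-1)^2}{4m}\,x^m. \tag{2.1}
$$
For $d\ge d_0$ we have $e^{-d}\le\theta\le2e^{-d}$, so both sums are positive and finite.

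**Theorem 2.1.** *Let $k=2$ and $d\ge d_0$. There are random integers $M,M'\ge0$ such that w.h.p.*
$$
\pi_1(Y)\cong\bigl\langle G,\,u_1,\dots,u_M,\,w_1,\dots,w_{M'}\bigm| u_i^2=a_i,\ w_jb_jw_j^{-1}=c_j\bigr\rangle*\Phi, \tag{2.2}
$$
*where $G$ is a subgroup of $\pi_1(Y)$ with property (T), $a_i,b_j,c_j\in G$, and $\Phi$ is free. Moreover, the following holds.*

1. *If $d\to\infty$ then $M=M'=0$ w.h.p.*
2. *If $d\to d_\infty<\infty$ then $M$ and $M'$ converge jointly in distribution to independent Poisson variables with means $\mu(d_\infty)$ and $\mu'(d_\infty)$.*
3. *If $d\le n^{1/2-\varepsilon}$ for a fixed $\varepsilon>0$ then $G$ is nonabelian w.h.p.*

**Corollary 2.2.** *Let $k=2$ and $d_0\le d\le n^{1/2-\varepsilon}$. The probability that $\pi_1(Y)$ is the free product of a nontrivial group with property (T) and a free group tends to $1$ if $d\to\infty$, and to $e^{-\mu(d_\infty)-\mu'(d_\infty)}$ if $d\to d_\infty<\infty$.*

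Since $\pi_1(Y)$ is free for small constant $d$, the threshold is at $d\asymp1$, as predicted in [HKP1]. It is coarse, in that no constant $d$ gives probability $1-o(1)$.

Our second theorem holds in every dimension. Set
$$
\nu=\frac{n^{k-2}}{10\,(k-2)!}\,\bigl(de^{-d}\bigr)^5 .
$$

**Theorem 2.3.** *Let $k\ge2$ and $d\ge d_0$, and let $\mathrm{Tor}$ be the torsion subgroup of $H_{k-1}(Y;\mathbb Z)$.*

1. *If $\nu\to0$ then $\mathrm{Tor}=0$ w.h.p.*
2. *If $k\ge3$ and $\nu\to\nu_\infty\in(0,\infty)$ then $\mathrm{Tor}\cong(\mathbb Z/2)^X$ w.h.p., where $X$ converges in distribution to a Poisson variable with mean $\nu_\infty$.*
3. *If $k\ge3$ and $\nu\to\infty$ then w.h.p. $\mathrm{Tor}$ has a direct summand $(\mathbb Z/2)^{\lfloor\nu/3\rfloor}$.*
4. *If $k=2$ then $\mathrm{Tor}\cong(\mathbb Z/2)^M$ w.h.p., with $M$ as in Theorem 2.1.*

*In particular, $\mathrm{Tor}=0$ w.h.p. if and only if $\nu\to0$.*

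**Remark 2.4.** For $k=2$, the conjecture of [ŁP] thus holds when $d\to\infty$ and fails for every large constant $d$. For $k\ge3$, torsion is present w.h.p. throughout the range $d_0\le d\le\frac{k-2}5\log n$. We do not compute $d_0$, and we make no claim about smaller $d$.

## 3. Notations

We write $p=d/n$. A *ridge* is a $k$-subset of $[n]$, and a *facet* is a $(k+1)$-subset that belongs to $Y$. For $k=2$ we say edges and triangles. The degree of a ridge is the number of facets containing it. We write $V(\cdot)$ for the set of vertices of a family of simplices.

*Excess.* A nonempty set $Z$ of facets is *strongly connected* if it can be listed so that each facet after the first shares a ridge with an earlier one. Its *excess*
$$
\operatorname{ex}(Z)=|Z|+k-|V(Z)|
$$
is the number of facets in such a list that bring no new vertex. The list may begin with any strongly connected subset of $Z$, so the excess is monotone.

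A set $F$ of ridges is *connected* if it is connected under the relation of lying in a common facet. Let $Z(F)$ be the set of facets that contain at least two ridges of $F$. For connected $F$ we put $\operatorname{ex}(F)=|Z(F)|+k-|V(F)|$. This equals $\operatorname{ex}(Z(F))$ if $|F|\ge2$.

*Defects.* Borrowing a term from coding theory, we call $F$ a *stopping set* if no facet contains exactly one ridge of $F$. Unions and components of stopping sets are stopping sets.

Let $\mathcal D$ be the union of all connected stopping sets with at most $\log n$ ridges. The components of $\mathcal D$ are the *defects*. The *bulk* $Y^\circ$ is obtained from $Y$ by deleting the ridges of $\mathcal D$ and all facets containing them.

In Sections 5–9 we assume that
$$
d_0\le d\le2k\log n. \tag{3.1}
$$

## 4. Main ideas of the proof

Let $k=2$. Żuk's criterion yields property (T) when all vertex links are good expanders. Each link is an Erdős–Rényi graph of mean degree about $d$, so for constant $d$ it is disconnected and has unbounded degrees. Nevertheless, its adjacency matrix $A$ and degree matrix $D$ satisfy
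$$
A-\mathbb EA\le3\sqrt d+2D/\sqrt d .
$$
On vertices of degree at least $0.9d$, the right-hand side is $O(D/\sqrt d)$, which is the bound that the criterion needs.

We therefore remove the edges of $Y$ of small degree. This damages other links, so we keep removing edges until every surviving edge has lost at most $11$ triangles. The process stops after producing clusters of logarithmic size. The pruned complex satisfies Żuk's criterion, and its fundamental group maps onto that of the bulk.

It remains to attach the defects, which have excess at most $2$. After collapsing, each nontrivial piece is either simply connected up to identifications of vertices, or an annulus, or a Möbius strip. Only the last two cases obstruct the free product decomposition.

For the homology we use coefficients in $\mathbb R/\mathbb Z$, which detect all primes at once. A minimal cocycle with connected support of size $s$ forces about $ns$ potential facets to be absent. The list of these is determined by $O(s)$ facets that are present. A first moment bound then confines all cohomology to the defects.

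## 5. Geometry of the defects

**Proposition 5.1** (Defects are small)**.** *W.h.p. every defect has at most $\log n$ ridges, and every $(k-1)$-subset of $[n]$ lies in fewer than $n/(2k)$ ridges of $\mathcal D$. For $k=2$, w.h.p. every defect has excess at most $2$.*

The proof uses two counting lemmas. A *configuration* is a pair $(F,Z)$, where $F$ is a set of ridges and $Z$ is a set of $(k+1)$-subsets. Its weight is $p^{|Z|}$. Its incidence graph is the bipartite graph on $F\sqcup Z$ given by inclusion.

**Lemma 5.2.** *Consider configurations with $|F|=s$ and $|Z|\le f$.*

1. *Fix a set $F_0$ of ridges. The configurations in which $F\supset F_0$ and every component of the incidence graph meets $F_0$ have total weight at most $C^{s+f}d^f$.*
2. *Let $0\le j\le3$. The configurations with connected incidence graph and $|Z|+k-|V(F)\cup V(Z)|\ge j$ have total weight at most $n^{k-j}C^{s+f}d^f$.*

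*Proof.* Explore the incidence graph from $F_0$ by breadth-first search. For each ridge, record how many new elements of $Z$ contain it. This gives at most $2^{s+f}$ possibilities in total. For each such element, record its additional vertex and which of its ridges lie in $F$. This gives at most $2^{k+1}n$ possibilities, each carrying a factor $p$. The record determines the configuration, which proves (1).

For (2), start from one of at most $n^k$ ridges. At least $j$ of the additional vertices have been seen before. Specifying $j$ of them replaces a factor $n^j$ by at most $f^j(k+f)^j\le C^f$. ∎

**Lemma 5.3.**

1. *Fix $m\ge1$ and $0\le j\le3$, and let $s_1,\dots,s_m\le2\log n$. Consider the $m$-tuples of disjoint connected stopping sets $F_i$, no two of which meet a common facet, with $|F_i|=s_i$ and $\operatorname{ex}(F_i)\ge j$. Their expected number is at most $\prod_i n^{k-j}e^{-0.95ds_i}$.*
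2. *A given set of $m\ge1$ ridges lies in a stopping set of size at most $\log^2n$ with probability at most $e^{-dm/2}$.*

*Proof.* Let $F$ consist of $s\le\log^2n$ ridges. The sets $\sigma\cup\{y\}$ with $\sigma\in F$ and $y\notin V(F)$ are distinct, and each contains exactly one ridge of $F$. If $F$ is a stopping set, none of them is a facet. This event has probability at most $(1-p)^{s(n-ks)}\le2e^{-ds}$, and it is independent of the facets inside $V(F)$.

For (1), choose at most $s_i-1$ facets that connect $F_i$. Add at most $j$ further facets of $Z(F_i)$ to obtain a configuration as in Lemma 5.2(2). The chosen facets are distinct for different $i$. The expectation is therefore at most $2\prod_in^{k-j}(Cd)^{s_i+2}e^{-ds_i}$, which suffices for $d\ge d_0$.

For (2), discard the components that miss the given set. Lemma 5.2(1) then gives the bound $\sum_{s\ge m}2(Cd)^se^{-ds}\le e^{-dm/2}$. ∎

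*Proof of Proposition 5.1.* Suppose that a defect has more than $\log n$ ridges. Unite its constituent stopping sets one at a time, keeping the union connected. This produces a connected stopping set with size in $(\log n,2\log n]$. By Lemma 5.3(1) with $j=0$, w.h.p. there is none. The same lemma with $j=3$ gives the claim on the excess.

Suppose now that all defects have at most $\log n$ ridges. Let $m=\lfloor\log n\rfloor$, and let $N_\tau$ be the number of ridges of $\mathcal D$ containing a given $(k-1)$-set $\tau$. By Lemma 5.3(2), the expectation of $\binom{N_\tau}m$ on this event is at most $\binom nme^{-dm/2}$. Markov's inequality bounds the probability that also $N_\tau\ge n/(2k)$ by $(4ke^{-d/2})^m\le n^{-k}$. A union bound over $\tau$ completes the proof. ∎

## 6. Quadratic form estimate on the links

In Sections 6–8 we take $k=2$. The link of a vertex $v$ is the graph on $[n]\setminus\{v\}$ in which $a$ and $b$ are adjacent if $vab$ is a triangle.

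**Proposition 6.1.** *W.h.p. the adjacency matrix $A$ and the degrees $D_a$ of every link satisfy, for all real vectors $f$,*
$$
\langle f,Af\rangle\le p\Bigl(\sum_af_a\Bigr)^2+\sum_a\Bigl(3\sqrt d+\frac{2D_a}{\sqrt d}\Bigr)f_a^2. \tag{6.1}
$$

This is a version of [ADK, Proposition 6.1]. The error term there involves the maximal degree, which is too large when $d$ is constant. We follow the same argument but estimate the error row by row.

We need two facts from [BBK, Theorem 2.5 and Lemma 4.1], in the form given in [ADK, Proposition 6.3 and Lemma 6.4]. Let $A$ be the adjacency matrix of the Erdős–Rényi graph on $N$ vertices with edge probability $d'/N$, and let $U=(A-\mathbb EA)/\sqrt{d'}$. The nonbacktracking matrix $B$ of $U$ has entries $B_{(a,b),(c,e)}=U_{ce}\mathbf 1_{b=c}\mathbf 1_{a\ne e}$.

* There are universal constants $C,c>0$ such that, for $4\le d'\le N^{2/13}$, the spectral radius satisfies $\mathbb P(\rho(B)\ge2)\le CN^{3-c\sqrt{d'}}$.
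* Suppose that $z^2\ne U_{ab}^2$ for all $a,b$. Then $z$ is an eigenvalue of $B$ if and only if $Q(z)-U(z)$ is singular, where $Q(z)$ is diagonal and
$$
U(z)_{ab}=\frac{zU_{ab}}{z^2-U_{ab}^2},\qquad Q(z)_{aa}=1+\sum_b\frac{U_{ab}^2}{z^2-U_{ab}^2}.
$$

*Proof of Proposition 6.1.* Each link is such a graph, with $N=n-1$ and $d'=Np$. By a union bound, w.h.p. $\rho(B)<2$ for all links.

Since $|U_{ab}|\le1$, the symmetric matrix $Q(z)-U(z)$ is then continuous and invertible for $z\in[2,\infty)$. It tends to the identity as $z\to\infty$. Hence $U(2)\le Q(2)$.

Put $r_a=\sum_bU_{ab}^2\le1+D_a/d'$. We have $Q(2)_{aa}\le1+r_a/3$ and $|U(2)_{ab}-U_{ab}/2|\le U_{ab}^2/6$. Using $2|f_af_b|\le f_a^2+f_b^2$, we find
$$
\langle f,Uf\rangle\le2\langle f,Q(2)f\rangle+\frac13\sum_ar_af_a^2\le\sum_a(2+r_a)f_a^2 .
$$
Multiplying by $\sqrt{d'}$ and using $\langle f,(\mathbb EA)f\rangle\le p(\sum_af_a)^2$ gives (6.1). ∎

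## 7. Property (T) for the bulk

**Proposition 7.1.** *W.h.p. every vertex lies in at least $0.7n$ edges of $Y^\circ$, and $\pi_1(Y^\circ)$ has property (T).*

We use Żuk's criterion [Żuk, BŚ]. Let $K$ be a finite connected pure $2$-dimensional simplicial complex. If the simple random walk on every vertex link has second largest eigenvalue less than $1/2$, then $\pi_1(K)$ has property (T).

Call an edge *light* if its degree is less than $0.9d$. Remove the light edges one at a time. Then, as long as possible, remove an edge that lies in at least $12$ triangles of $Y$ containing a previously removed edge. Let $\mathcal B$ be the set of removed edges.

The *pruned complex* $K$ consists of all vertices, the edges outside $\mathcal B$, and the triangles of $Y$ with no edge in $\mathcal B$. Each edge of $K$ has lost at most $11$ triangles, and so lies in at least $0.8d$ triangles of $K$.

**Lemma 7.2** (The pruning is local)**.** *W.h.p. every component of $\mathcal B$ has at most $\log n$ edges, and $\mathcal D\subset\mathcal B$.*

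We first deduce the proposition.

*Proof of Proposition 7.1.* For a vertex $v$, let $S_v=\{a\ne v:va\notin\mathcal B\}$. If $S_v$ is empty then, by Lemma 7.2, all components of the link of $v$ have at most $\log n$ vertices. The link then splits into two parts of size at least $n/3$ with no edge between them. The probability that some link does so is at most $n2^ne^{-dn/9}=o(1)$. So we may assume that every $S_v$ is nonempty.

Let $A'$ and $D'_a$ be the adjacency matrix and the degrees of the link of $v$ in $K$. On $S_v$, the matrix $A-A'$ is the adjacency matrix of a graph of maximal degree at most $11$, so its norm is at most $11$. Since $D_a\le D'_a+11$ and $D'_a\ge0.8d$, the bound (6.1) gives
$$
\langle f,A'f\rangle\le p\Bigl(\sum_af_a\Bigr)^2+\frac{10}{\sqrt d}\sum_aD'_af_a^2 \tag{7.1}
$$
for all $f$ supported in $S_v$.

Apply the min-max principle with the hyperplane $\sum_af_a=0$. It shows that the second largest eigenvalue of the random walk on this link is at most $10/\sqrt d<1/2$. Taking $f=\mathbf 1_{S_v}$ in (7.1) gives
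$$
|S_v|\ge0.8\,(1-10/\sqrt d)\,n\ge0.7n .
$$
Thus $K$ is connected and pure, and $\pi_1(K)$ has property (T). Also $K\subset Y^\circ$, by Lemma 7.2.

We now enlarge $K$. Whenever a triangle of $Y$ has exactly two edges in the current complex, we add this triangle and its third edge. This does not change the homotopy type. No edge of $\mathcal D$ is ever added, because $\mathcal D$ is a stopping set.

When the process ends, the missing edges form a stopping set contained in $\mathcal B$. Its components have at most $\log n$ edges, so it equals $\mathcal D$. Hence $Y^\circ$ is obtained from the enlarged complex by adding triangles only. It follows that $\pi_1(Y^\circ)$ is a quotient of $\pi_1(K)$, and so it has property (T). ∎

### 7.1. Proof of Lemma 7.2

W.h.p. the following two statements hold.

(a) Every edge has degree at most $20\log n$.

(b) Every set of $v\le\log^3n$ vertices spans at most $3v/2$ triangles.

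Indeed, (a) follows from Chernoff's bound and (3.1), and (b) fails with probability at most $\sum_vn^v(v^3p)^{3v/2}=o(1)$.

Consider the first time at which the removed set has a component $F$ with $s>\log n$ edges. By (a), $s\le1+40\log^2n$. By (b), $|Z(F)|\le3s$. Every edge of $F$ that is not light lies in at least $12$ triangles of $Z(F)$, so there are at most $9s/12$ such edges. Hence at least $s/4$ edges of $F$ are light.

For a fixed set $F$ of this size, consider for each of its edges the number of triangles containing it whose third vertex is outside $V(F)$. These numbers are independent of each other and of the triangles inside $V(F)$. By Chernoff's bound, each is less than $0.9d$ with probability at most $e^{-d/250}$. By Lemma 5.2(2), the probability that a set $F$ as above exists is at most
$$
n^2\sum_{s>\log n}(Cd)^s\,2^s\,e^{-ds/1000}=o(1).
$$

For the second claim, let $F$ be a stopping set with at most $\log n$ edges, and let $F'=F\setminus\mathcal B$. Each edge of $F'$ lies in at least $0.8d$ triangles of $K$, and each of these contains a second edge of $F'$. Thus at most $2|F'|$ vertices span at least $0.8d|F'|/3$ triangles. By (b), $F'$ is empty. ∎

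## 8. Attaching the defects

A *band* of length $m$ is a simplicial annulus or Möbius strip with $m$ triangles, each of which has exactly one boundary edge. It has $m$ interior edges, $m$ boundary edges and $m$ vertices. All its vertices lie on the boundary, and its excess is $2$.

A band in $Y$ is *essential* if all its interior edges and none of its boundary edges belong to $\mathcal D$. We define $M$ and $M'$ as the numbers of essential Möbius strips and essential annuli.

**Proposition 8.1.** *W.h.p. (2.2) holds, where $G$ is the image of $\pi_1(Y^\circ)$ in $\pi_1(Y)$, and $a_i,b_j,c_j$ are represented by the boundary circles of the essential bands.*

**Proposition 8.2.** *If $d\to d_\infty<\infty$ then $(M,M')$ converges in distribution to a pair of independent Poisson variables with means $\mu(d_\infty)$ and $\mu'(d_\infty)$.*

### 8.1. Proof of Proposition 8.1

We work on the events of Propositions 5.1 and 7.1. As long as some edge of $\mathcal D$ lies in exactly one triangle, we delete the edge and the triangle. These collapses preserve the homotopy type and do not affect $Y^\circ$.

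Each remaining edge of $\mathcal D$ that lies in no triangle contributes a free generator. The other remaining edges of $\mathcal D$ split into components with respect to the remaining triangles. For such a component $F$, let $Z$ be the set of remaining triangles that contain an edge of $F$. We call $Z$ a *piece*. It has the following properties.

* $Z$ is strongly connected and $\operatorname{ex}(Z)\le2$.
* Each edge of $F$ lies in at least two triangles of $Z$.
* Each triangle of $Z$ has at least two edges in $F$, and any other edge of it lies in $Y^\circ$.

In particular, different pieces meet only inside $Y^\circ$. We distinguish two cases.

*Case 1: some vertex link of $Z$ contains a cycle.* The cone over this cycle is a disc of excess $1$. List the triangles of $Z$ starting with this disc. At most one later triangle brings no new vertex.

We build a complex $\hat Z$ from the disc by gluing each later triangle along those of its edges that have already appeared. If there is only one such edge, we give the triangle a fresh third vertex. Only the exceptional triangle can have two or three old edges, and in that case no vertex has been duplicated. So every triangle is glued along an edge, a path of two edges, or its whole boundary. Hence $\hat Z$ is simply connected. The natural map $\hat Z\to Z$ is bijective on edges and on triangles.

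Let $\hat Z_0$ consist of all vertices of $\hat Z$ and its edges outside $F$. Attaching $Z$ amounts to gluing $\hat Z$ along the map $\hat Z_0\to Y^\circ$. By van Kampen's theorem, this kills the images of the loops of $\hat Z_0$ and adds $r-1$ free generators, where $r$ is the number of components of $\hat Z_0$. All new relations lie in $\pi_1(Y^\circ)$.

*Case 2: all vertex links of $Z$ are forests.* Let $Z$ have $v$ vertices, $e$ edges and $f$ triangles. The total number of components of the links is $2e-3f$, so $2e-3f\ge v$. The incidence graph of all edges and triangles of $Z$ is connected. Its cycle rank $\beta=2f-e+1$ therefore satisfies
$$
2\beta\le f+2-v\le2 .
$$
The subgraph on $F\sqcup Z$ has minimal degree at least $2$. Hence $\beta=1$, this subgraph is the unique cycle, and each edge outside $F$ lies in a single triangle of $Z$.

Equality now holds throughout, so $v=f$, $e=2f$, and every link is connected. The links have degrees at most $2$, so they are paths. Thus $Z$ is a connected surface with boundary and with Euler characteristic $0$, and it is an essential band.

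This band is attached to $Y^\circ$ along its boundary. A Möbius strip adds a generator $u$ and a relation $u^2=a$. An annulus adds a generator $w$ and a relation $wbw^{-1}=c$.

Conversely, let $\Sigma$ be an essential band. None of its triangles can be the first of them to be collapsed, so $\Sigma$ lies in a piece $Z$. List $Z$ starting with $\Sigma$. Every further triangle brings a new vertex. The last one would have two edges that lie in no other triangle of $Z$, and one of these would belong to $F$. This is impossible, so $Z=\Sigma$.

We have proved (2.2) with a quotient of $\pi_1(Y^\circ)$ in place of $G$. Replacing this quotient by its image in $\pi_1(Y)$ only adds relations that already hold. ∎

### 8.2. Proof of Proposition 8.2

In this proof, $\theta$ is evaluated at $d_\infty$. Fix $R\in\mathbb N$. Call a band *$R$-essential* if some connected stopping set with at most $R$ edges contains all its interior edges, and no such set also contains a boundary edge.

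If the interior edges of a band lie in $\mathcal D$, then they lie in a single defect, whose excess is at least $2$. This defect also contains every boundary edge that lies in $\mathcal D$. So the essential and the $R$-essential bands coincide if all defects of excess at least $2$ have at most $R$ edges. By Lemma 5.3(1) and Proposition 5.1, this fails with probability at most $e^{-R}+o(1)$.

Condition on the presence of finitely many vertex-disjoint bands, and explore $Y$ from their edges for $R+1$ generations. The number of triangles found is tight, and w.h.p. each of them has a fresh vertex. In the limit, each edge of each band is the root of an independent branching complex. In this complex, every edge has a $\mathrm{Poisson}(d_\infty)$ number of child triangles, and each triangle has two child edges (compare [ALLM, LiP]).

Call the root *loose* if it lies in a finite stopping set of its branching complex. An edge is loose exactly when each of its child triangles has a loose child edge. Hence the probability of being loose is the limit of the iteration $\theta_0=0$, $\theta_{i+1}=e^{-d_\infty(1-\theta_i)^2}$, which is $\theta$.

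In the limiting complex, the interior edges of a band lie in a finite stopping set if and only if they are all loose. This set can include a given boundary edge if and only if that edge is loose as well. So a copy of a band $\Sigma$ of length $m$ is $R$-essential with a limiting probability $q_R(\Sigma)$ that satisfies
$$
q_R(\Sigma)\le\theta^m,\qquad\lim_{R\to\infty}q_R(\Sigma)=\theta^m(1-\theta)^m .
$$
For vertex-disjoint copies, these events are asymptotically independent.

Every nonempty proper subcomplex of a band has more vertices than triangles (Lemma A.1). Overlapping bands therefore contribute $O(1/n)$ to each joint factorial moment. By the method of moments, the numbers of $R$-essential copies of the finitely many bands $\Sigma$ of length $m\le R$ converge to independent Poisson variables with means $d_\infty^mq_R(\Sigma)/|\mathrm{Aut}\,\Sigma|$.

Finally, let $R\to\infty$. Since $2d_\infty\theta<1$, Lemma A.1 and dominated convergence give the means (2.1). ∎

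## 9. Localization of the homology

We return to general $k\ge2$. For a stopping set $F$, let $H(F)$ be the quotient of $\mathbb Z^F$ by the restrictions $\partial T|_F$ of the boundaries of all facets $T$.

**Proposition 9.1.** *W.h.p. $H_{k-1}(Y;\mathbb Z)\cong\bigoplus_FH(F)$, where the sum runs over the defects.*

A *Möbius cone* is a set $F$ of five ridges $\tau\cup\{y_i,y_{i+1}\}$, $i\in\mathbb Z/5$, where $|\tau|=k-2$ and the $y_i$ are distinct vertices outside $\tau$. We require that the facets containing a ridge of $F$ be exactly the five sets $\tau\cup\{y_i,y_{i+1},y_{i+2}\}$. A Möbius cone is a connected stopping set of excess $2$.

**Lemma 9.2** (Smallest sources of torsion)**.** *A Möbius cone $F$ has $H(F)\cong\mathbb Z/2$. If $F$ is any other connected stopping set and $H(F)$ has torsion, then $\operatorname{ex}(F)\ge2$ and $|F|\ge6$.*

### 9.1. Proof of Proposition 9.1

Restricting cycles to $\mathcal D$ defines a homomorphism $H_{k-1}(Y;\mathbb Z)\to\bigoplus_FH(F)$. Let $\mathbb T=\mathbb R/\mathbb Z$. The dual homomorphism sends a $\mathbb T$-valued cocycle supported in $\mathcal D$ to its class in $H^{k-1}(Y;\mathbb T)$. It suffices to prove that this dual map is bijective. We write $\delta$ for the coboundary operator of the full simplex on $[n]$.

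*Injectivity.* Let $\phi$ be supported in $\mathcal D$, with $\phi(\sigma)\ne0$. By Proposition 5.1, there is a vertex $y\notin\sigma$ such that $\sigma\cup\{y\}$ contains no other ridge of $\mathcal D$. Then $\delta\phi\ne0$, so $\phi$ is not a coboundary.

*Surjectivity.* In a given class, choose a cocycle with the smallest possible support. Its restriction $\phi$ to a component $F$ of the support is again a cocycle of $Y$. It has the smallest support in its own class, since otherwise the original support could be reduced. The set $F$ is a connected stopping set. It remains to show that w.h.p. every such $F$ has size $s\le\log n$.

For each vertex $y$, the cochain $\sigma\mapsto\delta\phi(y\sigma)$ differs from $\phi$ by a coboundary, so its support has size at least $s$. Summing over $y$ gives the inequality of [MW],
$$
|\operatorname{supp}\delta\phi|\ge\frac{ns}{k+1}. \tag{9.1}
$$

Let $L\subset\mathbb Z^F$ be the lattice generated by the vectors $\partial T|_F$, where $T$ is a facet. Choose at most $s$ of these vectors that form a basis of $L\otimes\mathbb Q$. Each has norm at most $\sqrt{k+1}$. By Hadamard's inequality, they generate a sublattice of index at most $(k+1)^{s/2}$ in $L$. Adding a generator that is not yet in the sublattice at least halves the index. At most $s-1$ further facets connect $F$.

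We obtain a set $Z$ of at most $(k+2)s$ facets that generates $L$, such that $(F,Z)$ has a connected incidence graph. The configuration $(F,Z)$ determines $L$, and hence the set
$$
\mathcal N(F,Z)=\bigl\{T\subset[n]:|T|=k+1,\ \partial T|_F\notin L\bigr\}.
$$
No element of this set is a facet. Since $\phi$ vanishes on $L$, the set contains $\operatorname{supp}\delta\phi$.

By (9.1), we need only consider configurations with $|\mathcal N(F,Z)|\ge ns/(k+1)$. For each of them, the probability that $Z$ is present and $\mathcal N(F,Z)$ is absent is at most $p^{|Z|}e^{-ds/(k+1)}$. By Lemma 5.2(2), the total probability for $s>\log n$ is at most
$$
n^k\sum_{s>\log n}(Cd)^{(k+2)s}e^{-ds/(k+1)}=o(1).\qquad∎
$$

### 9.2. Proof of Lemma 9.2

A *circuit* of length $m\ge3$ is a cyclic sequence of distinct ridges $\sigma_1,\dots,\sigma_m$ such that the sets $T_i=\sigma_i\cup\sigma_{i+1}$ are distinct facets, each containing exactly two of these ridges.

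Order the vertices of $\sigma_1$, and pass from $\sigma_i$ to $\sigma_{i+1}$ by replacing one vertex in its position. The relation given by $\partial T_i$ identifies the two oriented ridges. After $m$ steps, the vertices of $\sigma_1$ have been permuted. The $m$ relations present $\mathbb Z$ if this permutation is even, and $\mathbb Z/2$ if it is odd. In the second case we call the circuit *odd*. A Möbius cone is an odd circuit, which proves the first claim.

*Step 1: odd circuits.* Let $\tau=\bigcap_i\sigma_i$ and $j=k-|\tau|$, and let $v$ be the number of vertices of the circuit outside $\tau$. Each of these vertices enters at some step, so $v\le m$. Hence the facets $T_i$ have excess $m+j-v\ge j$. An odd circuit has $j\ge2$, and so it has excess at least $2$.

A vertex that leaves at one step cannot return at the next, since $T_i\ne T_{i+1}$. Therefore $mj\le v(m-2)$, and $j\le m-2$. Suppose now that $m\le5$.

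If $j=3$, then $m=v=5$ and the ridges are $\tau\cup\{y_i,y_{i+1},y_{i+2}\}$. The permutation is a three-cycle, so the circuit is not odd.

If $j=2$, the sets $\sigma_i\setminus\tau$ are the edges of a graph. This graph has no triangle. Indeed, two edges of a triangle would be consecutive in the circuit, and their facet would contain three of its ridges. If the graph is bipartite, each replacement preserves the sides, and the permutation is trivial. So an odd circuit with $m\le5$ has $m=5$, and its graph is a five-cycle.

*Step 2: the excess.* Suppose that $H(F)$ has torsion. Then the matrix with rows $\partial T|_F$, $T\in Z(F)$, is not totally unimodular. Assume that $\operatorname{ex}(F)\le1$, and list $Z(F)$ as in Section 3. A facet after the first that brings a new vertex shares exactly one ridge with its predecessors.

The exceptional facet $T$, if there is one, shares at most two. Otherwise every pair of vertices of $T$ would lie in an earlier facet. Let $T'$ be the facet that introduced the last vertex of $T$. The facets between $T'$ and $T$ create only pairs that contain their own new vertex. So $T\subset T'$, which is absurd.

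Hence the incidence graph has at most one cycle. A minimal square submatrix with determinant outside $\{0,\pm1\}$ has at least two nonzero entries in every row and column. It must therefore be this cycle, which is then an odd circuit. This contradicts Step 1, so $\operatorname{ex}(F)\ge2$.

*Step 3: the size.* Assume that $|F|\le5$. By Camion's theorem [Sch, Theorem 19.3], a $\{0,\pm1\}$-matrix that is not totally unimodular has a nonsingular square submatrix with an even number of nonzero entries in each row. Here this number is $2$ or $4$.

Suppose that a row $T$ has four nonzero entries. Two facets share at most one ridge. So every other row contains the fifth ridge $\sigma\not\subset T$ and one ridge of $T$. But $\sigma$ has $k-1$ vertices in common with at most two ridges of $T$. The submatrix would thus have at most three rows, a contradiction.

So every row has two nonzero entries. The rows form the edges of a graph with as many edges as vertices, and this graph contains a cycle. Its rows are linearly independent, so it is an odd circuit. By Step 1, $F$ consists of five ridges $\tau\cup\{y_i,y_{i+1}\}$, and the five corresponding facets are present. Since $F$ is a stopping set, it is a Möbius cone. ∎

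## 10. Proofs of the results in Section 2

For $d=2k\log n$, Lemma 5.3(1) shows that $\mathcal D$ is empty w.h.p. Then $H_{k-1}(Y;\mathbb Z)=0$ and, for $k=2$, $\pi_1(Y)$ has property (T). Both properties persist when facets are added. For larger $d$ we therefore take $G=\pi_1(Y)$ and $M=M'=0$, and only Theorem 2.1(3) needs a further argument. Otherwise we assume (3.1).

*Proof of Theorem 2.3.* Let $X$ be the number of Möbius cones, so that $\mathbb EX=(1+o(1))\nu$. We claim that its factorial moments satisfy, for fixed $m$,
$$
\mathbb E(X)_m=(1+o(1))\nu^m+O\Bigl(d^5e^{-d}\sum_{1\le l<m}\nu^l\Bigr). \tag{10.1}
$$
The vertex-disjoint tuples give the main term. For the upper bound, we choose the cones one after another.

A cone that shares no facet with its predecessors shares no ridge with them, and it contributes a factor of at most $(1+o(1))\nu$. A cone that shares $i\ge1$ facets has at most $5-i$ new vertices. It contributes $O(d^5e^{-d})$ if it has a new ridge. Otherwise all its facets are old, and it contributes $O(1)$. The first cone that shares a facet has a new ridge, because its predecessors are facet-disjoint and it would otherwise coincide with one of them. This proves (10.1).

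Let $W$ be the sum of $|F|^5$ over the defects with $\operatorname{ex}(F)\ge2$ and $6\le|F|\le\log n$. By Lemma 5.3(1), for fixed $m$,
$$
\mathbb EW\le\omega,\qquad\mathbb EW^m\le(\omega+m\log^5n)^m,\qquad\text{where }\omega=n^{k-2}e^{-5.5d}\le e^{-d/2}\nu. \tag{10.2}
$$
The term $m\log^5n$ accounts for repeated defects in the expansion of $W^m$.

By Propositions 5.1 and 9.1 and Lemma 9.2, the following holds w.h.p. At least $X-W$ Möbius cones are defects, and each gives a direct summand $\mathbb Z/2$. Moreover, if $W=0$ then $\mathrm{Tor}\cong(\mathbb Z/2)^X$.

In case (1), $X=W=0$ w.h.p. In case (2), $d\to\infty$, so $W=0$ w.h.p., and (10.1) gives the Poisson limit.

In case (3), Chebyshev's inequality and (10.1) give $X\ge0.9\nu$ w.h.p. Passing to subsequences, we may assume that $d\to\infty$ or that $d$ is bounded. If $d\to\infty$, then $W\le\nu/2$ w.h.p. by Markov's inequality. If $d$ is bounded, then $\nu\asymp n^{k-2}$, and (10.2) gives $\limsup\mathbb P(W>\nu/2)\le2^{-m}$ for every $m$. This proves (3).

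For $k=2$, the sum in Proposition 9.1 is $H_1(Y,Y^\circ;\mathbb Z)$. Since $Y^\circ$ is connected, this is the abelianization of the quotient of $\pi_1(Y)$ by the normal closure of $G$. By Proposition 8.1, its torsion subgroup is $(\mathbb Z/2)^M$, which proves (4). The final assertion follows from (1)–(4) and Proposition 8.2 by passing to subsequences. ∎

For the remaining proofs we need two results of [BHK]. If $k=2$ and $d\le n^{1/2-\varepsilon}$, then w.h.p. $\pi_1(Y)$ is nontrivial. Moreover, w.h.p. every null-homotopic loop of length $\ell$ has a filling by at most $C_\varepsilon\ell$ triangles.

*Proof of Theorem 2.1.* The decomposition (2.2) follows from Propositions 7.1 and 8.1. Every essential band gives a defect of excess at least $2$, so Lemma 5.3(1) implies (1). Claim (2) is Proposition 8.2.

We turn to (3). If $d\ge4\log n$, then $G=\pi_1(Y)$ is perfect and nontrivial, hence nonabelian. Otherwise, add each possible triangle independently with probability $n^{-0.9}$, and call the resulting Linial–Meshulam complex $Y^+$. By the case just treated, $\pi_1(Y^+)$ is nonabelian w.h.p.

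By Proposition 7.1, any two vertices have at least $0.3n$ common neighbours in $Y^\circ$. So w.h.p. every edge lies in a triangle of $Y^+$ whose other two edges are in $Y^\circ$. Hence $G$ maps onto $\pi_1(Y^+)$, and $G$ is nonabelian. ∎

*Proof of Corollary 2.2.* By Theorem 2.1, it suffices to treat bounded $d$ and to show that w.h.p. the required decomposition forces $M=M'=0$.

We first show that w.h.p. no $b_j$ is trivial. The maximal length of an essential band is tight, so we may consider an annulus $\Sigma$ of bounded length. If one of its boundary circles is null-homotopic, then it bounds a $2$-chain in a subcomplex of bounded size containing $\Sigma$. Distinct strongly connected components share no edge. So the circle already bounds in the strongly connected component $Z$ that contains $\Sigma$.

By Lemma 5.2(2), w.h.p. all strongly connected sets of bounded size have excess at most $2$. Thus $Z$ is obtained from $\Sigma$ by adding triangles with new vertices, and it retracts onto $\Sigma$. This is a contradiction, because the circle generates $H_1(\Sigma;\mathbb Z)$.

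Now suppose that $\pi_1(Y)=G'*\Phi'$, where $G'$ has property (T) and $\Phi'$ is free. A group with property (T) fixes a vertex whenever it acts on a tree without inversions [Wat]. After conjugating the decomposition, we may therefore assume that $G\subset G'$.

The presentation (2.2) is that of a graph of groups whose vertex groups are $G$ and cyclic groups. (Note that $b_j$ and $c_j$ have the same order, since they are conjugate in $\pi_1(Y)$.) As $G'$ is nonabelian and has property (T), it is conjugate into $G$. So $G$ and $G'$ have the same normal closure. Taking the quotient gives
$$
\Phi'\cong(\mathbb Z/2)^{*M}*\langle w_1,\dots,w_{M'}\rangle*\Phi,
$$
where the middle factor is free on the $w_j$. Hence $M=0$.

If $M'\ge1$, then $w_1G'w_1^{-1}\cap G'$ contains the nontrivial element $c_1$. Free factors are malnormal, so $w_1\in G'$. But $w_1$ is nontrivial in the quotient above. Hence $M'=0$. ∎

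## Appendix A. Enumeration of bands

**Lemma A.1.** *Möbius bands have length at least $5$, and annular bands have length at least $6$. In these ranges, the sum of $1/|\mathrm{Aut}\,\Sigma|$ over the isomorphism classes of bands of length $m$ equals*
$$
\frac{2^m-2m(m-2)}{4m}\ \text{ for Möbius strips},\qquad\frac{2^m-2(m-1)^2}{4m}\ \text{ for annuli}.
$$
*Every nonempty proper subcomplex of a band has more vertices than triangles.*

*Proof.* Mark an interior edge, call its endpoints left and right, and choose a direction of travel. There are $4m$ markings, and the automorphism group acts freely on them.

Crossing a triangle replaces the left or the right endpoint. So a marked band is described by a word $\mathbf w\in\{L,R\}^m$, together with a straight or a twisted gluing of the last edge to the first. We count the words for which the glued complex has no loops and no multiple edges. Let $a$ be the number of letters $L$.

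For the straight gluing, the boundary circles have lengths $a$ and $m-a$, and both must be at least $3$. Two interior edges have the same endpoints exactly when the letters $L$ are cyclically consecutive. This leaves
$$
\sum_{a=3}^{m-3}\Bigl(\binom ma-m\Bigr)=2^m-2(m-1)^2
$$
words.

For the twisted gluing, the boundary is the cycle $\mathbb Z/m$. After $l$ letters $L$ and $r$ letters $R$, the interior edge joins $l$ to $a+r$. The complex is simplicial exactly when all differences $a-l+r$ lie in $[2,m-2]$, which requires $m\ge4$.

These differences count the letters $L$ in the windows of length $m$ of the periodic word $\mathbf w\bar{\mathbf w}$, where the bar exchanges $L$ and $R$. Up to this exchange, the periodic word is determined by the set of positions in $\mathbb Z/m$ at which the letter changes. This can be any set of odd size.

Some window contains one of the two letters at most once exactly when this set is a single point, or consists of three points of which two are adjacent. There are $m+m(m-3)$ such sets. This leaves $2^m-2m(m-2)$ words, which is zero for $m=4$.

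Finally, consider $j$ triangles of a band, with $1\le j<m$. Their boundary edges span at least $j$ vertices. Equality holds only if these edges form a whole boundary circle of an annulus. In that case the triangles also contain a vertex of the other circle. ∎
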